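\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmNoNumber}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{cnv}[thm]{Convention}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fsl}{\mathfrak{sl}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
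\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\fpt}{fpt}
\DeclareMathOperator{\ini}{in}

\begin{document}

\title[Representation growth in positive characteristic]{On the representation growth of semisimple groups\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a compact open subgroup of a simply connected semisimple group over a non-archimedean local field. In characteristic zero, Aizenbud and Avni proved that the degree of representation growth of $\Gamma$ is bounded by an absolute constant. We prove this in every positive characteristic. The degree is always at most $22$, and it is at most $2$ for $\SL_n(\FF_q[[t]])$ with $n\geq5$. For the lattices $\SL_n(\FF_q[t])$ with $n\ge 5$ we obtain the bound $2+1/(n-1)$.

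The proof has two parts. We construct monomial orders for which the entries of a sum of boundedly many commutators have squarefree, pairwise coprime lead terms, so that these entries satisfy Fedder's criterion for $F$-purity. We then show, without resolution of singularities, that Fedder's criterion bounds the volume of sublevel sets over a local field. In particular, the $F$-pure threshold is a lower bound for the exponent of integrability.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a profinite group, and let $\Irr(\Gamma)$ be its set of continuous irreducible complex characters. The \emph{representation zeta function} of $\Gamma$ is
\[
\zeta_\Gamma(s):=\sum_{\chi\in\Irr(\Gamma)}\chi(1)^{-s}.
\]
Its abscissa of convergence $\alpha(\Gamma)$ is the degree of polynomial growth, as a function of $N$, of the number of irreducible representations of dimension at most $N$.

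The basic examples are the compact open subgroups of $G(K)$, where $G$ is a semisimple group over a non-archimedean local field $K$. For $G=\SL_2$ the abscissa is $1$ by \cite{Jaikin, HS}. The first general upper bounds grow with the dimension of $G$, see \cite{LM, Jaikin}. Larsen and Lubotzky \cite{LL} found the absolute lower bound $1/15$ for isotropic groups, and raised the problem of an upper bound that is independent of the rank.

When $K$ has characteristic zero, this problem was solved by Aizenbud and Avni \cite{AA16}; for example, they proved that $\alpha(\SL_n(\ZZ_p))<22$. Their starting point is a formula of Frobenius, which expresses $\zeta_\Gamma(2g-2)$ through the number of solutions of
\begin{equation}\label{eq:surface}
[a_1,b_1]\cdots[a_g,b_g]=1
\end{equation}
in the finite quotients of $\Gamma$. They showed that the variety \eqref{eq:surface} has rational singularities once $g$ exceeds an absolute constant, and counted its points on a resolution. It is now known that $g=2$ suffices, by Budur \cite{Budur} in type $A$ and by Herbig, Schwarz and Seaton \cite{HSS} in general. Arithmetic lattices are treated in \cite{AA18}.

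Now let $K=\FF_q((t))$. Reduction from characteristic zero applies only when the characteristic $p$ is large in terms of $G$; compare \cite{AA18, AKOV}. It therefore says nothing about the sequence $\SL_n(\FF_q[[t]])$ for a fixed $q$. Resolution of singularities and the exponential map are both unavailable, and to our knowledge no bound independent of $n$ was known for any $q$. Our main result solves the problem in positive characteristic.

\begin{thmNoNumber}[Theorem \ref{thm:local}]
Let $K$ be a local field of characteristic $p>0$, let $G$ be a simply connected semisimple group over $K$, and let $\Gamma$ be a compact open subgroup of $G(K)$.
\begin{enumerate}[\quad\rm(1)]
\item One has $\alpha(\Gamma)\le22$.
\item If $G$ has type $A_\ell$ with $\ell\ge4$, then $\alpha(\Gamma)\le2$.
\item If $G$ has type $B_\ell$, $C_\ell$ or $D_\ell$ with $\ell\ge5$, and $p\neq2$ in type $C_\ell$, then $\alpha(\Gamma)\le6$.
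\end{enumerate}
\end{thmNoNumber}

The group $G$ need not be split, and (1) has no restriction on $p$. Simple connectedness cannot be dropped, since $\PGL_p(\FF_q[[t]])$ has infinitely many linear characters. Outside of case (2), our constants are larger than the bound $2$ known in characteristic zero. For split groups the estimates are uniform in $q$, and this gives a global result.

\begin{thmNoNumber}[Theorem \ref{thm:global}, Corollary \ref{cor:lattice}]
Let $n\ge5$, and let $q$ be any prime power. The profinite completion of $\SL_n(\FF_q[t])$ has abscissa at most $2+1/(n-1)$.
\end{thmNoNumber}

The method comes from the work of Pandey, Tarasova and Walther on nullcones \cite{PTW}. For generic matrices $Y$ and $Z$, they construct a monomial order in which the middle index $k$ of the lead term $y_{ik}z_{kj}$ of $(YZ)_{ij}$ moves with both $i$ and $j$. The lead terms along a triangle of entries are then pairwise coprime, and this yields a Frobenius splitting in all characteristics at once. We apply their idea to the quadratic part of \eqref{eq:surface}.

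\begin{thmNoNumber}[Theorem \ref{thm:width}]
Let $\fg$ be the Lie algebra of a simply connected almost simple group in characteristic $p>0$. For some $g\le12$, the product $f$ of the coordinates of
\[
\fg^{2g}\longrightarrow[\fg,\fg],\qquad (X_1,Y_1,\dots,X_g,Y_g)\longmapsto\sum_i[X_i,Y_i],
\]
satisfies $f^{p-1}\notin\fm^{[p]}$, where $\fm$ is the ideal of the origin. For $\fsl_n$ with $n\ge5$, one may take $g=2$.
\end{thmNoNumber}

Two further ideas enter the construction of our orders. We separate $XY$ from $YX$ by the weight that Knutson used for the diagonal commutator scheme \cite{Knutson}, and we select the middle index by a quadratic weight, as in Strassen's degeneration of matrix multiplication \cite{Strassen}. In characteristic zero, other weight degenerations of the same map appear in \cite{AA16}. For a single commutator of $3\times3$ matrices, $F$-purity was studied in \cite{Kadyrsizova}.

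It remains to pass from $F$-purity to the counting of points. In positive characteristic, Glazer and Hendel \cite{GH} showed that $|f|^{-s}$ is locally integrable for some $s>0$, with a bound in terms of the complexity of $f$. We need the exact exponent, and the next theorem provides it.

\begin{thmNoNumber}[Theorem \ref{thm:volume}]
Let $X$ be a smooth variety of dimension $N$ over $K=\FF_q((t))$, let $a\in X(K)$, and let $f$ be a regular function with $f^{p-1}\notin\fm_a^{[p]}$. Then in a neighborhood of $a$ in $X(K)$, the set where $|f|\le q^{-s}$ has volume $O(s^Nq^{-s})$.
\end{thmNoNumber}

The reason is that a Frobenius splitting gives, on a tame cover, a volume form fixed by the Cartier operator. By a theorem of Kato, such a form is a sum of logarithmic forms, and these can be integrated directly.

\section{Testing a quadratic map for $F$-purity}

Let $\kk$ be a field of characteristic $p>0$. For an ideal $\fm$ and a power $Q$ of $p$, we write $\fm^{[Q]}$ for the ideal generated by the $Q$-th powers of the elements of $\fm$. In a polynomial ring, $\fm$ denotes the ideal of the origin. A \emph{quadratic map} between finite dimensional vector spaces is a map whose coordinates are quadratic forms.

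\begin{dfn}
A quadratic map $\mu\colon V\to U$ with coordinates $\mu_1,\dots,\mu_c$ is \emph{$F$-pure} if $(\mu_1\cdots\mu_c)^{p-1}\notin\fm^{[p]}$.
\end{dfn}

This is Fedder's condition \cite{Fedder} for the $F$-purity of a complete intersection. The socle of $\kk[U]/\fm^{[p]}$ is spanned by the $(p-1)$-st power of the product of the coordinates. Hence $\mu$ is $F$-pure precisely when
\[
\mu^*\colon\kk[U]/\fm^{[p]}\longrightarrow\kk[V]/\fm^{[p]}
\]
is injective. In particular, the condition is independent of the coordinates, and it is unaffected by extending $\kk$.

\begin{lem}\label{lem:rules}
Let $\mu\colon V\to U$ be a quadratic map.
\begin{enumerate}[\quad\rm(1)]
\item If $\mu$ is $F$-pure, so is its composite with a linear surjection $U\to U'$.
\item If the composite of a linear map $V'\to V$ with $\mu$ is $F$-pure, so is $\mu$.
\item Let $0=U_0\subseteq\dots\subseteq U_r=U$ be subspaces, and let $\nu_i\colon V_i\to U_i$ be quadratic maps such that each $V_i\to U_i/U_{i-1}$ is $F$-pure. Then $\sum\nu_i\colon\prod V_i\to U$ is $F$-pure.
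\item Let $l_1,\dots,l_r$ be linear forms on $V$. If $l_1\cdots l_r\,\mu_1\cdots\mu_c$ has a squarefree lead term in some monomial order, then the restriction of $\mu$ to $l_1=\dots=l_r=0$ is $F$-pure.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (1) and (2) follow from the description by injectivity.

In (3) we may assume $r=2$. Take coordinates on $U$ that include coordinates on $U/U_1$, and let $f$ be the product of the coordinates of $\nu_1+\nu_2$. The part of $f^{p-1}$ of least degree in the variables of $V_2$ is $f_1^{p-1}f_2^{p-1}$, where $f_i$ is the product of the coordinates of $V_i\to U_i/U_{i-1}$. These two factors involve disjoint sets of variables, and neither lies in the monomial ideal $\fm^{[p]}$. So $f^{p-1}\notin\fm^{[p]}$.

In (4), the lead term of $(l_1\cdots l_r\,\mu_1\cdots\mu_c)^{p-1}$ is not in $\fm^{[p]}$, so neither is this polynomial. The $l_i$ have distinct lead terms, so they are part of a system of coordinates. Expanding in that system gives the claim.
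\end{proof}

\begin{cnv}\label{cnv:order}
We specify a monomial order by integer weights $w_1,w_2,w_3$ on the variables. Among monomials of equal degree, the one with the lexicographically \emph{smallest} triple of weights leads. Remaining ties are broken by a fixed monomial order. Weights that are not specified are zero, and $\ini(f)$ is the lead monomial of $f$.
\end{cnv}

\section{Sums of commutators are $F$-pure}

\subsection{Generalities}
Let $\fg$ be the Lie algebra of a split, simply connected, almost simple group of rank $\ell$ over $\kk$. Fix a Chevalley basis. Write $e_i,f_i$ for the root vectors of the simple roots and their negatives. The elements $h_i=[e_i,f_i]$ form a basis of the Cartan subalgebra $\ft$. We regard the types $A_1$ and $B_2$ as $C_1$ and $C_2$.

Set $\fg':=[\fg,\fg]$. Then $\fg'=\fg$, except in type $C_\ell$ with $p=2$. In that case $\fg'$ is spanned by $\ft$ and the short root vectors, and has codimension $2\ell$. Let $g(\fg)$ be the least $g$ for which the map
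\[
\fg^{2g}\longrightarrow\fg',\qquad(X_1,Y_1,\dots,X_g,Y_g)\longmapsto[X_1,Y_1]+\dots+[X_g,Y_g],
\]
is $F$-pure. Our task is to bound $g(\fg)$ independently of $\ell$ and $p$.

\subsection{Constructing the monomial orders}
Let $X,Y,X',Y'$ be $n\times n$ matrices of indeterminates, and let $c_{ij}$ be the entries of $[X,Y]+[X',Y']$. Since $p$ may divide $n$, we treat the four traces as additional equations. We first show the outcome in the smallest case where all diagonal equations are included.

\begin{exa}
Let $n=5$. In the array below, an entry $k$ in position $(i,j)$ means $\ini(c_{ij})=x_{ik}y_{kj}$, and an entry $k'$ means $\ini(c_{ij})=x'_{ik}y'_{kj}$:
\[
\begin{pmatrix}
\ast&5&2&3&4\\
5'&1&5&2&3\\
4'&1'&1&5&2\\
3'&4'&1'&5'&1\\
2'&3'&4'&1'&\bullet
\end{pmatrix}.
\]
The entry $c_{11}$ is redundant, and $\ini(c_{55})=x'_{35}y'_{53}$. No symbol is repeated in a row or in a column, so the corresponding lead terms are coprime. The lead terms of the traces are $x_{11},y_{55},x'_{55},y'_{11}$. These variables, as well as $x'_{35}$ and $y'_{53}$, occur in no other lead term.
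\end{exa}

\begin{lem}\label{lem:typeA}
Let $n\ge3$. Consider the traces of $X,Y,X',Y'$, the entries $c_{ij}$ with $i\ne j$, and, if $n\ge5$, the entries $c_{22},\dots,c_{nn}$. There is a monomial order in which the lead terms of these polynomials are squarefree and pairwise coprime.
\end{lem}

\begin{proof}
Fix a permutation $\sigma$ of $\{1,\dots,n\}$ with $\sigma(1)=1$ and $\sigma(2)=n$. Put $a_i=i-1$ for $i\le n-2$, and $a_i=i$ for $i\ge n-1$. Define
\begin{gather*}
w_1(x_{ik})=k,\qquad w_1(y_{kj})=-k,\qquad w_1(x'_{ik})=k-2i,\qquad w_1(y'_{kj})=2j-k,\\
w_2(x_{i,\sigma(r)})=(r+a_i)^2-2ia_i,\qquad w_2(y_{\sigma(r),j})=j^2-2rj,\qquad w_3(x'_{ik})=i.
\end{gather*}
The \emph{mirror image} of an unprimed variable is obtained by adding a prime and replacing each index $i$ by $n+1-i$. Extend $w_2$ to the primed variables by giving mirror images equal weights.

\textbf{Part 1: the first weight.} The terms of the $(i,j)$-entries of $XY$, $YX$, $X'Y'$, $Y'X'$ have $w_1$-weights
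\[
0,\qquad j-i,\qquad 2(j-i),\qquad j-i,
\]
respectively. So the part of $c_{ij}$ of least $w_1$-weight is $(XY)_{ij}$ if $i<j$, is $(X'Y')_{ij}$ if $i>j$, and is all of $c_{ii}$ if $i=j$. The traces have lead terms $x_{11}$, $y_{nn}$ and their mirror images $x'_{nn}$, $y'_{11}$.

\textbf{Part 2: the off-diagonal entries.} We have
\begin{equation}\label{eq:square}
w_2\big(x_{i,\sigma(r)}\,y_{\sigma(r),j}\big)=(r+a_i-j)^2+2a_i(j-i).
\end{equation}
If $i<j$, then $1\le j-a_i\le n$, and \eqref{eq:square} has its unique minimum at $r=j-a_i$. Thus
\[
\ini(c_{ij})=m_{ij}:=x_{i,\sigma(j-a_i)}\,y_{\sigma(j-a_i),j}\qquad\text{for } i<j.
\]
The lead terms below the diagonal are the mirror images of these.

\textbf{Part 3: the diagonal entries.} Let $n\ge5$. We have
\[
c_{ii}=\sum_{k\ne i}\big(x_{ik}y_{ki}-x_{ki}y_{ik}+x'_{ik}y'_{ki}-x'_{ki}y'_{ik}\big).
\]
By \eqref{eq:square}, all monomials in these sums have nonnegative $w_2$-weight. The ones of weight zero are $m_{ii}=x_{i1}y_{1i}$ for $2\le i\le n-2$, and their mirror images $x'_{in}y'_{ni}$ for $3\le i\le n-1$. Taking $w_3$ into account gives
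\[
\ini(c_{ii})=m_{ii}\ \ (2\le i\le n-2),\quad
\ini(c_{n-1,n-1})=x'_{n-1,n}\,y'_{n,n-1},\quad
\ini(c_{nn})=x'_{3n}y'_{n3}.
\]
The last two are the mirror images of $m_{22}$ and $m_{n-2,n-2}$, which differ because $n\ge5$.

\textbf{Part 4: coprimality.} By symmetry it suffices to consider $x_{11}$, $y_{nn}$ and the monomials $m_{ij}$ with $i<j$ or $2\le i=j\le n-2$. Since $i\mapsto a_i$ is injective, each of the two factors of $m_{ij}$ determines $(i,j)$. The variable $x_{11}$ could only divide $m_{11}$, which is not on the list. The variable $y_{nn}=y_{\sigma(2),n}$ could only divide a monomial $m_{in}$ with $a_i=n-2$, and no $a_i$ has this value.
\end{proof}

Next let $\fg$ have type $B_n$, $C_n$ or $D_n$, with $n\ge3$. The roots $\varepsilon_i-\varepsilon_j$ generate a subalgebra $\fs\cong\fsl_n$. Let $\fu$ be the span of the remaining positive root spaces, and put $\fu'=\fu\cap\fg'$. As an $\fs$-module, $\fu$ consists of the symmetric matrices in type $C_n$ and of the alternating matrices in type $D_n$, with action $A\cdot B=AB+BA^{\mathrm T}$. In type $B_n$ it is the sum of the alternating matrices and the standard module, and we write the coordinates of the latter as an extra column $b_{1,n+1},\dots,b_{n,n+1}$.

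\begin{lem}\label{lem:radical}
The bracket induces an $F$-pure map $(\fs+\fu)\times(\fs+\fu)\to(\fs+\fu')/\fs$.
\end{lem}

\begin{proof}
Put $\delta=1$ in type $C_n$ and $\delta=0$ otherwise. Restrict the bracket to pairs
\[
(A+z'e',\ B+ze),\qquad A\in\fs,\ B\in\fu,\ z,z'\in\kk.
\]
Here $e,e'$ are the root vectors of $\varepsilon_1-\varepsilon_3$ and $\varepsilon_2+\varepsilon_3$ if $\delta=0$, and of $\varepsilon_1-\varepsilon_2$ and $\varepsilon_1+\varepsilon_2$ if $\delta=1$. Since $e'$ is central in $\fu$, the bracket is $A\cdot B-zz'[e,e']$ modulo $\fs$. The coordinates of $A\cdot B$ are
\[
u_{ij}=\sum_k(a_{ik}b_{kj}+b_{ik}a_{jk})\qquad(i<j\le n),
\]
together with $u_{i,n+1}=\sum_ka_{ik}b_{k,n+1}$ in type $B_n$, and $u_{ii}=2\sum_ka_{ik}b_{ki}$ in type $C_n$ with $p\ne2$. The term $zz'[e,e']$ adds a nonzero multiple of $zz'$ to the coordinate $(1,2-\delta)$ and affects no other. If $\delta=1$ and $p=2$, this term and this coordinate are both absent.

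Regard $A$ as a generic matrix. The variables of $B$ are the $b_{kj}$ with $k<j+\delta$. Define
\[
w_1(a_{ik})=i,\qquad w_2(b_{kj})=j,\qquad w_3(a_{ik})=(i+k-\delta)^2,\qquad w_3(b_{kj})=-2kj.
\]
Then $\tr A$ has lead term $a_{11}$, and the coordinate $(1,2-\delta)$ has lead term $zz'$. In any other $u_{ij}$, the weight $w_1$ selects the terms $a_{ik}b_{kj}$, and among these $w_2$ selects the ones with $k<j+\delta$. Their $w_3$-weight is $(i+k-\delta-j)^2$ plus a quantity independent of $k$. Therefore
\[
\ini(u_{ij})=a_{i,\,j-i+\delta}\;b_{j-i+\delta,\,j}.
\]
Each factor determines $(i,j)$, and $a_{11}$ does not occur since $(i,j)\neq(1,2-\delta)$. Now apply parts (4) and (2) of Lemma \ref{lem:rules}.
\end{proof}

\subsection{The bound in all types}

\begin{thm}\label{thm:width}
In every characteristic $p>0$, the number $g(\fg)$ is bounded as follows:
\[
\begin{array}{l|c}
A_\ell,\ \ell\ge4&2\\
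A_2,\ A_3&3\\
B_\ell,\ C_\ell,\ D_\ell,\ \ell\ge5&4\\
B_3,\ B_4,\ C_3,\ C_4,\ D_4&5
\end{array}
\qquad\qquad
\begin{array}{l|c}
C_1,\ C_2,\ p=2&6\\
C_1,\ C_2,\ p\ne2&10\\
G_2,\ F_4&9\\
E_6,\ E_7,\ E_8&12
\end{array}
\]
\end{thm}

\begin{proof}
We use Lemma \ref{lem:rules} throughout.

\emph{Type $A$.} For $\ell\ge4$ the bound follows from Lemma \ref{lem:typeA}. For $\ell=2,3$, that lemma shows that two commutators give an $F$-pure map to $\fg/\ft$. The commutator $[\sum x_ie_i,\sum y_if_i]=\sum x_iy_ih_i$ gives an $F$-pure map to $\ft$.

\emph{Types $B_n$, $C_n$, $D_n$ with $n\ge3$.} Apply Lemma \ref{lem:radical} to $\fu$ and to its opposite $\fu_-$. It shows that $g(\fs)+2$ commutators give an $F$-pure map to $\fs+\fu'+\fu'_-$, in which $X_1$ and $Y_1$ range over $\fs$. The target is a hyperplane of $\fg'$ complementary to $h_n$. Replace $X_1,Y_1$ by $X_1+xe_n$ and $Y_1+yf_n$, with new variables $x,y$. The coefficient of $h_n$ becomes $xy$, and the other coordinates are unchanged modulo $(x,y)$. If $f_0$ and $f$ are the old and new products of coordinates, then the coefficient of $(xy)^{p-1}$ in $f^{p-1}$ is $f_0^{p-1}$. Hence $g(\fg)\le g(\fs)+2$.

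\emph{Types $C_1$, $C_2$, $G_2$.} If $[u,v]\neq0$, then $(x,y)\mapsto[xu,yv]$ is an $F$-pure map to a line. In types $C_1$ and $C_2$, every Chevalley basis vector in $\fg'$ is a bracket, so $g(\fg)\le\dim\fg'$. In type $G_2$, three commutators suffice for the subalgebra $\fsl_3$ spanned by $\ft$ and the long root vectors. Each of the six short root vectors is, up to sign, the bracket of a long and a short root vector.

\emph{Types $E_6$, $E_7$, $E_8$, $F_4$.} These root systems are unions of three closed subsystems of type $D_5$, $D_6$, $D_8$, $B_4$, respectively; this is the triality decomposition, see \cite{LandsbergManivel}. The images $I_1,I_2,I_3$ of the three corresponding simply connected Lie algebras contain all root vectors and coroots, so they span $\fg$. In type $E$, the filtration $I_1\subseteq I_1+I_2\subseteq\fg$ gives $g(\fg)\le3\cdot4$. In type $F_4$, the subalgebra $I_1$ already contains $\ft$ and all long root vectors. The short roots of each of the other two subsystems need two commutators by Lemma \ref{lem:radical}, so $g(\fg)\le5+2+2$.
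\end{proof}

\section{$F$-purity bounds volumes over local fields}

\subsection{Generalities}
From now on $K=\FF_q((t))$ and $\OO=\FF_q[[t]]$. We normalize $|t|=q^{-1}$ and $\vol(\OO)=1$, and extend the absolute value to an algebraic closure $\overline K$. We begin with a crude estimate; compare \cite{GH}.

\begin{lem}\label{lem:crude}
Suppose that $F\in\OO[[x_1,\dots,x_N]]$ has a term of degree at most $e$ whose coefficient has valuation at most $b$. Then
\[
\vol\{x\in(t^{b+1}\OO)^N : |F(x)|\le q^{-r}\}\le q^{C-\kappa r}\qquad\text{for all } r\ge0,
\]
where $C$ and $\kappa>0$ depend only on $N,e,b$. If $e=2$, one may take $\kappa=1/2$.
\end{lem}

\begin{proof}
Write $F(t^{b+1}x)=t^cF_1(x)$, where $F_1$ is a restricted power series over $\OO$ with nonzero reduction. Then $c\le(b+1)e+b$, so the reduction has degree at most $e$. After the measure-preserving substitution $x_i\mapsto x_i+x_1^{(e+1)^{i-1}}$ for $i\ge2$, the reduction is a constant multiple of a monic polynomial in $x_1$, of a degree $D$ bounded in terms of $N$ and $e$. If $e=2$, a linear substitution achieves this with $D\le2$, because a nonzero linear or quadratic form does not vanish on all of $\FF_q^N$.

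The case $D=0$ is trivial. Otherwise fix $x_2,\dots,x_N\in\OO$. By Weierstrass preparation, $F_1$ is a unit times a monic polynomial of degree $D$ in $x_1$. So $|F_1|\le\rho$ forces $x_1$ to lie within $\rho^{1/D}$ of one of $D$ roots, and such $x_1$ form a set of volume at most $D\rho^{1/D}$.
\end{proof}

Let $L$ be a function field in $N$ variables over $\overline K$, with separating transcendence basis $x_1,\dots,x_N$, and let $Q=p^e$. The monomials $x^i$ with $0\le i_1,\dots,i_N<Q$ form a basis of $L$ over $L^Q$. Put
\[
T\Big(\sum_i c_i^Q\,x^i\Big):=c_{(Q-1,\dots,Q-1)}.
\]
The Cartier operator $\mathcal C$ on $N$-forms satisfies $\mathcal C^e(h\,dx)=T(h)\,dx$, where $dx=dx_1\wedge\dots\wedge dx_N$; see \cite[\S1.3]{BK}. We use the surjectivity statement in the Bloch--Gabber--Kato theorem, in the following form.

\begin{thm}[{\cite{Kato}, \cite[Theorem 2.1]{BlochKato}}]\label{thm:Kato}
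Every $\omega\in\Omega^N_L$ with $\mathcal C(\omega)=\omega$ is a finite sum of forms $\frac{dh_1}{h_1}\wedge\dots\wedge\frac{dh_N}{h_N}$ with $h_i\in L^\times$.
\end{thm}

\subsection{The volume estimate}
Volumes near a smooth point are computed in \'etale coordinates centered at that point.

\begin{thm}\label{thm:volume}
Let $X$ be a smooth $K$-variety of dimension $N$, let $a\in X(K)$, and let $Q=p^e>1$. Suppose that $\varphi$ is regular at $a$ and $\varphi\notin\fm_a^{[Q]}$.
\begin{enumerate}[\quad\rm(1)]
\item There are a compact open neighborhood $U$ of $a$ in $X(K)$ and a constant $C$ with
\[
\vol\{x\in U : |\varphi(x)|\le q^{-(Q-1)s}\}\le q^{C}s^Nq^{-s}\qquad\text{for all } s\ge1.
\]
\item If $X$, $a$, $\varphi$ and the coordinates are defined over $\FF_p$, then $U$ may be taken to be the set of $\OO$-points reducing to $a$, and $C$ may be taken independent of $q$.
\end{enumerate}
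\end{thm}

\begin{proof}
Shrink $X$ so that $X=\Spec R$ is connected and has \'etale coordinates $x_1,\dots,x_N$ centered at $a$. We write $A\ll B$ if $A\le q^CB$ for a constant $C$.

\textbf{Step 1: a splitting.} The ring $R$ is free over its subring $KR^Q$, with basis the monomials $x^i$ with exponents below $Q$. Since $\varphi\notin\fm_a^{[Q]}$, some coefficient $u$ of $\varphi$, say that of $x^i$, does not vanish at $a$. Invert $u$, and put
\[
\psi:=u^{-1}\varphi\prod_jx_j^{Q-1-i_j}.
\]
Then $T(\psi)=1$. Let $U$ be a small ball around $a$. On $U$ we have $|\psi|\ll|\varphi|$.

\textbf{Step 2: a logarithmic form.} Let $R'=(R\otimes\overline K)[y]/(y^{Q-1}-\psi)$. This cover is \'etale where $\psi\ne0$, so the $x_i$ form a separating transcendence basis on each of its components. The form $\omega=dx/y$ satisfies
\[
\mathcal C^e(\omega)=T(\psi/y^Q)\,dx=\omega.
\]
For $\theta\in\FF_Q$, the form
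\[
\sum_{i=0}^{e-1}\mathcal C^i(\theta\omega)=\sum_{i=0}^{e-1}\theta^{p^{-i}}\mathcal C^i(\omega)
\]
is fixed by $\mathcal C$. The automorphisms of $\FF_Q$ are linearly independent, so $\omega$ is an $\FF_Q$-linear combination of these forms. Apply Theorem \ref{thm:Kato} on each component, extend the resulting functions by $1$ to the other components, and separate numerators from denominators. This gives a finite sum
\begin{equation}\label{eq:log}
\omega=\sum_j\lambda_j\,\frac{dh_{j1}}{h_{j1}}\wedge\dots\wedge\frac{dh_{jN}}{h_{jN}},\qquad\lambda_j\in\FF_Q,
\end{equation}
in which the $h_{ji}$ are nonzerodivisors of $R'$. They are defined over a finite extension $K'$ of $K$. Taking norms, we find $0\ne H\in R$ that is divisible in $R'$ by $\psi$ and by every $h_{ji}$. The identity \eqref{eq:log} holds wherever $H\ne0$.

\textbf{Step 3: integration.} For $r\ge1$ put $U_r=\{x\in U : |H(x)|\ge q^{-r}\}$. We claim that
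\begin{equation}\label{eq:polylog}
\int_{U_r}|\psi|^{-1/(Q-1)}\,|dx|\ll r^N.
\end{equation}
The group $K^\times/(K^\times)^{Q-1}$ has at most $(Q-1)^2$ elements. For each representative $b$, let $X_b$ be the \'etale $X$-scheme given by $bz^{Q-1}=\psi$ and $H\ne0$. Every point of $U_r$ lifts to a $K$-point of some $X_b$. Enlarge $K'$ to contain a root $\beta$ of $\beta^{Q-1}=b$, and substitute $y=\beta z$. Then \eqref{eq:log} is an identity of $K'$-valued forms on $X_b(K)$, and $|\omega|=|\psi|^{-1/(Q-1)}|dx|$. So it suffices to bound the integral of a single term
\[
\frac{|dh_1\wedge\dots\wedge dh_N|}{|h_1\cdots h_N|}
\]
over the preimage $S$ of $U_r$ in $X_b(K)$.

The functions $h_i$ and $H/h_i$ are bounded above $U$, so $q^{-r}\ll|h_i|\ll1$ on $S$. Thus $S$ is a union of $\ll r^N$ pieces on which each $|h_i|$ has a constant value $\rho_i$. Fix one piece. Choose an $\OO$-basis $(v_l)$ of the valuation ring of $K'$, and write $h_i=\sum_lv_lh_i^{(l)}$ with regular functions $h_i^{(l)}$ on $X_b$ defined over $K$. On our piece $|h_i^{(l)}|\le q\rho_i$. Moreover,
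\[
|dh_1\wedge\dots\wedge dh_N|\le\sum_{l_1,\dots,l_N}\big|dh_1^{(l_1)}\wedge\dots\wedge dh_N^{(l_N)}\big|.
\]
By B\'ezout's theorem, there is a number $D$ such that each fiber of each map
\[
\big(h_1^{(l_1)},\dots,h_N^{(l_N)}\big)\colon X_b(K)\longrightarrow K^N
\]
has at most $D$ points where the Jacobian is nonzero. By the change of variables formula, each summand has integral at most $Dq^N\rho_1\cdots\rho_N$ over the piece. Dividing by $\rho_1\cdots\rho_N$ and summing over the pieces proves \eqref{eq:polylog}.

\textbf{Step 4: conclusion.} For $U$ small enough, Lemma \ref{lem:crude} gives $\kappa>0$ with $\vol(U\smallsetminus U_r)\ll q^{-\kappa r}$. On the set where $|\varphi|\le q^{-(Q-1)s}$, the integrand in \eqref{eq:polylog} is $\gg q^s$. Hence this set has volume $\ll r^Nq^{-s}+q^{-\kappa r}$. Taking $r=\lceil s/\kappa\rceil$ proves (1).

For (2), carry out Steps 1 and 2 once, over $\FF_p$ and its algebraic closure. The coordinates identify the $\OO$-points reducing to $a$ with $(t\OO)^N$. Above this set, $\psi/\varphi$, $y$, $h_{ji}$ and $H/h_{ji}$ have absolute value at most $1$, and Lemma \ref{lem:crude} applies to $H$ with $b=0$. The field $K'$ is generated over $K$ by a fixed finite field and at most $(Q-1)^2$ roots $\beta$, so its degree is bounded. The functions $h_i^{(l)}$ and the equations of $X_b$ have bounded degree, so $D$ is bounded. Thus every exponent $C$ above is independent of $q$.
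\end{proof}

For a nonzero ideal $\fa\subseteq\fm_a$, let $\nu(Q)$ be the largest integer $\nu$ with $\fa^\nu\not\subseteq\fm_a^{[Q]}$. The \emph{$F$-pure threshold} \cite{TW} of $\fa$ at $a$ is $\fpt_a(\fa)=\lim\nu(Q)/Q$. Write $|\fa|$ for the maximum of the absolute values of a finite set of generators.

\begin{cor}
The function $|\fa|^{-s}$ is integrable near $a$ for every $s<\fpt_a(\fa)$.
\end{cor}

\begin{proof}
Choose $Q$ with $s<\nu(Q)/(Q-1)$, and $\varphi\in\fa^{\nu(Q)}\smallsetminus\fm_a^{[Q]}$. Near $a$ we have $|\varphi|\ll|\fa|^{\nu(Q)}$. By Theorem \ref{thm:volume}, the set where $|\fa|\le q^{-m}$ has volume $\ll m^Nq^{-m\nu(Q)/(Q-1)}$. Now sum over $m$.
\end{proof}

\section{Representation growth is uniformly bounded}

\subsection{Generalities}
Let $G$ be a simply connected, absolutely almost simple group over $K$, of dimension $d$ and absolute rank $\ell$, with Lie algebra $\fg$. Since $F$-purity can be tested over $\overline K$, Theorem \ref{thm:width} applies to $\fg$.

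Let $\Gamma'$ be an open subgroup of a profinite group $\Gamma$. Each $\chi\in\Irr(\Gamma)$ lies over some $\chi'\in\Irr(\Gamma')$. Then $\chi(1)\ge\chi'(1)$, and at most $[\Gamma:\Gamma']$ characters lie over a given $\chi'$. Hence
\begin{equation}\label{eq:index}
\zeta_\Gamma(s)\le[\Gamma:\Gamma']\,\zeta_{\Gamma'}(s)\qquad\text{for } s\ge0.
\end{equation}
So it suffices to treat small open subgroups of $G(K)$.

Choose \'etale coordinates $\xi_1,\dots,\xi_d$ centered at $1\in G$. After rescaling them, the group law is given by power series over $\OO$, and the sets $\Gamma_m=(t^m\OO)^d$ with $m\ge1$ are open normal subgroups of $\Gamma_1$; see \cite[Part II, Chapter IV]{Serre}. Further rescaling makes $\Gamma_1$ as small as we wish. For $2r\le m$, the group $\Gamma_{m-r}/\Gamma_m$ is isomorphic to $(\OO/t^r)^d$, and $\Gamma_1$ acts on it through the adjoint representation.

By the \emph{split case} we mean that $G$ is a Chevalley group over $\FF_p$ and that the $\xi_i$ are defined over $\FF_p$. No rescaling is then made, and $\Gamma_m$ is the kernel of $G(\OO)\to G(\OO/t^m)$.

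\subsection{The level and the degree of a character}
The \emph{level} of a character is the least $m\ge1$ such that $\Gamma_m$ acts trivially. The next lemma is an application of Clifford theory.

\begin{lem}\label{lem:level}
There are constants $\kappa>0$ and $C$ such that $\chi(1)\ge q^{\kappa m-C}$ for every $\chi\in\Irr(\Gamma_1)$ of level $m$. In the split case they may be chosen independent of $q$. For a fixed $K$, in type $C_\ell$ one may take $\kappa=\ell/4$.
\end{lem}

\begin{proof}
Let $m\ge2$ and $r=\lfloor m/2\rfloor$. The characters of $\Gamma_{m-r}/\Gamma_m$ are given by linear forms $Z$ on $\OO^d\subseteq\fg$, taken modulo $t^r$. The restriction of $\chi$ contains one with $|Z|=1$, and $\chi(1)$ is at least the size of the $\Gamma_1$-orbit of $Z$ modulo $t^r$.

No nonzero element of $\fg^*$ is fixed by $G$. Indeed, over $\overline K$ such an element vanishes on the root spaces, and also on the brackets $h_i$, which span $\ft$. The root subgroups generate $G$ over $\overline K$, and act on $\fg$ by polynomials of degree at most $3$. Therefore the linear map that sends $Z$ to the $3$-jet at $1$ of
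\[
\gamma\longmapsto Z\circ\Ad(\gamma)-Z
\]
is injective. So there is a number $b$ such that, whenever $|Z|=1$, some coordinate of this function has a term of degree at most $3$ and valuation at most $b$. In the split case the linear map is defined over $\FF_p$, so $b=0$ works. By Lemma \ref{lem:crude}, the stabilizer of $Z$ modulo $t^r$ in $\Gamma_{b+1}$ has volume at most $q^{C-\kappa r}$. After renaming constants, this proves the first two assertions.

If $G$ is a form of $\SL_2$, the root subgroups act with degree at most $2$. The same argument then shows that the orbit has size at least a constant times $q^{r/2}$.

In type $C_\ell$, the group $G$ is either $\Sp_{2\ell}$ or the unitary group of the standard hermitian form in $\ell$ variables over the quaternion division algebra \cite{Tits}. In both cases it contains a product $H_1\times\dots\times H_\ell$ of $K$-forms of the long root subgroups $\SL_2$. The conjugates of a long root vector span $\fg$, so the conjugates of each $\Lie(H_i)$ do as well. Since $\Gamma_1$ is Zariski dense in $G$, every $Z\ne0$ has a $\Gamma_1$-conjugate that is nonzero on every $\Lie(H_i)$. By compactness of the set $|Z|=1$, we may choose this conjugate so that the norms of the restrictions are bounded below, independently of $Z$.

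Now $H_j$ acts trivially on $\Lie(H_i)$ for $j\ne i$. Applying the case of $\SL_2$ to a small open subgroup of each $H_i(K)$, we see that the orbit of $Z$ modulo $t^r$ has size at least a constant times $q^{\ell r/2}$.
\end{proof}

\subsection{Main results}

\begin{thm}\label{thm:local}
Let $G$ be a simply connected semisimple group over a local field $K$ of characteristic $p>0$, and let $\Gamma$ be a compact open subgroup of $G(K)$. Then $\alpha(\Gamma)\le22$. If $G$ is absolutely almost simple, then
\[
\alpha(\Gamma)\le\begin{cases}
2g(\fg)+6&\text{in type $C_\ell$ with $p=2$},\\
2g(\fg)-2&\text{otherwise}.
\end{cases}
\]
\end{thm}

\begin{proof}
The group $G$ is a product of Weil restrictions of simply connected, absolutely almost simple groups, and the zeta function of a product is the product of the zeta functions. By \eqref{eq:index} and Theorem \ref{thm:width}, it is enough to prove the displayed bound for $\Gamma=\Gamma_1$.

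Put $g=g(\fg)$, $c=\dim\fg'$ and $N=2gd$. Let $W\colon G^{2g}\to G$ be the product of $g$ commutators. Number the coordinates so that $d\xi_1,\dots,d\xi_c$ restrict to a basis of the dual of $\fg'$. At the identity, the expansion of $\xi_i\circ W$ begins with the quadratic form $d\xi_i\big(\sum_j[X_j,Y_j]\big)$. Hence
\[
f:=\prod_{i=1}^c\xi_i\circ W\qquad\text{satisfies}\qquad f^{p-1}\notin\fm^{[p]},
\]
because the lowest degree form of $f^{p-1}$ does so.

Apply Theorem \ref{thm:volume} to $\varphi=f^{p-1}$ with $Q=p$. We may assume that $\Gamma_1^{2g}$ lies in the resulting neighborhood $U$. If $W(x)\in\Gamma_m$, then $|f(x)|\le q^{-cm}$. So the probability $P_m$ that a random element of $\Gamma_1^{2g}$ is mapped into $\Gamma_m$ is at most $q^Cm^Nq^{-cm}$.

The formula of Frobenius states that \eqref{eq:surface} has $|\Delta|^{2g-1}\zeta_\Delta(2g-2)$ solutions in a finite group $\Delta$. For $\Delta=\Gamma_1/\Gamma_m$ it gives
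\begin{equation}\label{eq:Frobenius}
\zeta_{\Gamma_1/\Gamma_m}(2g-2)=|\Gamma_1/\Gamma_m|\,P_m\le q^Cm^Nq^{(d-c)m}.
\end{equation}
Sort the characters by level and use Lemma \ref{lem:level}. For $\delta>0$ we get
\[
\zeta_{\Gamma_1}(2g-2+\delta)\le\sum_{m\ge1}q^Cm^Nq^{(d-c)m}\,q^{-\delta(\kappa m-C)}.
\]
This series converges when $\delta>(d-c)/\kappa$. In type $C_\ell$ with $p=2$ we have $(d-c)/\kappa=2\ell/(\ell/4)=8$. In all other cases $d=c$.
\end{proof}

\begin{thm}\label{thm:global}
Let $G$ be a simply connected, almost simple Chevalley group of rank $\ell$ over $\FF_p$, and assume $p\ne2$ in type $C_\ell$. Let $v$ range over a set of places of a global field of characteristic $p$, with completed valuation rings $\OO_v$. Then
\[
\alpha\Big(\prod_vG(\OO_v)\Big)\le2g(\fg)-2+\frac1\ell.
\]
\end{thm}

\begin{proof}
Keep the notation of the previous proof, and fix $\delta>1/\ell$. The zeta function is the product of the local ones, and each of these converges at $2g-2+\delta$. The sum of $q_v^{-s}$ over all places converges for $s>1$, where $q_v$ is the size of the residue field. So it suffices to show that
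\begin{equation}\label{eq:Euler}
\zeta_{G(\OO)}(2g-2+\delta)=1+O(q^{-\ell\delta}+q^{-2})
\end{equation}
as $q$ tends to infinity through the powers of $p$.

Put $M_m(q)=\zeta_{G(\OO/t^m)}(2g-2)$. By Theorem \ref{thm:volume}(2), the constant in \eqref{eq:Frobenius} is independent of $q$. With \eqref{eq:index} this gives
\begin{equation}\label{eq:uniform}
M_m(q)\le q^Cm^N\qquad\text{for all $m$ and $q$}.
\end{equation}

We claim that $M_m(q)$ is bounded in $q$ for each fixed $m$. Let $J_m$ be the scheme of morphisms from $\Spec\FF_p[t]/(t^m)$ to $W^{-1}(1)$, so that
\[
\#J_m(\FF_q)=|G(\OO/t^m)|^{2g-1}M_m(q).
\]
By \eqref{eq:uniform} and the Lang--Weil estimate, $\dim J_m\le m(2g-1)d+C$ for all $m$. To remove the constant, we use the inequality $\dim J_{km}\ge k\dim J_m$; compare \cite{Mustata}. To prove it, work over $\overline\FF_p$. A component of $J_m$ of maximal dimension is stable under rescaling $t$, so it contains a constant morphism $z$. Fix distinct scalars $a_1,\dots,a_k$. Consider the family over the $u$-line whose fiber at $u$ consists of the morphisms from the scheme $\prod_i(t-a_iu)^m=0$ to $W^{-1}(1)$. This fiber is $J_m^k$ for $u\ne0$ and $J_{km}$ for $u=0$. Semicontinuity of fiber dimension along the section $z$ gives the inequality. Letting $k$ grow, we obtain $\dim J_m\le m(2g-1)d$, which proves the claim.

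By \eqref{eq:uniform} and Lemma \ref{lem:level}, there is a number $m_0$, independent of $q$, such that the characters of level above $m_0$ contribute $O(q^{-2})$ to \eqref{eq:Euler}. For large $q$, every nontrivial irreducible character of $G(\OO)$ has degree at least a constant times $q^\ell$. In level $1$ this is the bound of Landazuri and Seitz \cite{LS}. In higher level, the degree is at least the size of the $G(\FF_q)$-orbit of a nonzero element of $\fg^*(\FF_q)$. For $q>3$ this orbit is not a point, by the proof of Lemma \ref{lem:level}, so the same bound applies to its permutation representation. Thus the nontrivial characters of level at most $m_0$ contribute $O(M_{m_0}(q)\,q^{-\ell\delta})=O(q^{-\ell\delta})$.
\end{proof}

\begin{cor}\label{cor:lattice}
For $n\ge5$ and every prime power $q$, the profinite completion of $\SL_n(\FF_q[t])$ has abscissa at most $2+1/(n-1)$.
\end{cor}

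\begin{proof}
By the congruence subgroup property \cite{BMS}, this completion is $\prod_v\SL_n(\OO_v)$, where $v$ ranges over the finite places of $\FF_q(t)$. Apply Theorems \ref{thm:width} and \ref{thm:global}.
\end{proof}

Our constants outside type $A$ reflect the number of commutators used in Theorem \ref{thm:width}. A positive answer to the next question would lower them to $2$ whenever $\fg$ is perfect.

\begin{que}
Is $g(\fg)\le2$ for every simply connected almost simple group with $\fg=[\fg,\fg]$?
\end{que}

\end{document}
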